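\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ad}{Ad}

\title[CF-normality of powers of rationals]{On the continued fraction normality of powers of rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

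\begin{abstract}
We show that for fixed $k$ and every large $b$, almost all of the fractions $a^k/b^k$ in $(0,1)$ have a continued fraction expansion of the expected length and with the Gauss--Kuzmin digit frequencies. In particular, concatenating the expansions of the squares of the rationals gives a continued fraction normal number. This is the analogue of Besicovitch's theorem on $0.1491625\dots$, and it answers a question of Vandehey.

We deduce this from the equidistribution of the points $n^k\xi$, $n\le N$, on a closed horocycle whose length is an arbitrary fixed power of $N$, under an explicit and essentially necessary condition on $\xi$. We also prove a non-divergence estimate for the values of any real polynomial on such horocycles.
\end{abstract}

\maketitle

\section{Introduction}

Every real number $x$ has a continued fraction (CF) expansion $a_0+[a_1,a_2,\dots]$, which terminates exactly when $x$ is rational. Given a finite block $A$ of positive integers, let $C_A$ be the set of $x\in[0,1)$ whose digits $a_1a_2\dots$ begin with $A$, and let
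\[
\mu(C_A)=\frac{1}{\log 2}\int_{C_A}\frac{dx}{1+x}
\]
be its Gauss measure. An irrational number is \emph{CF-normal} if each block $A$ occurs among its digits with limiting frequency $\mu(C_A)$. Almost every number has this property. The simplest explicit examples are modeled on the classical constructions in base $10$.

In base $10$, one obtains a normal number by concatenating the positive integers (Champernowne \cite{Champernowne}), the primes (Copeland and Erd\H{o}s \cite{CE}), or the squares (Besicovitch \cite{Besicovitch}; see \cite{DE} for other polynomials). The first two constructions have known CF analogues. Adler, Keane, and Smorodinsky \cite{AKS} concatenated the expansions of all rationals in $(0,1)$, and Vandehey \cite{V} concatenated those with prime numerator and denominator. In the same paper, Vandehey asked whether the third construction has an analogue too: do the rationals with square numerator and denominator give a CF-normal number?

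The answer is yes, and squares can be replaced by any power.

\begin{cor}\label{cor:main}
Let $k\ge1$. List the reduced fractions in $(0,1)$ by denominator and then by numerator. The number obtained by concatenating the CF expansions of their $k$th powers
\[
\frac{1}{2^k},\ \frac{1}{3^k},\ \frac{2^k}{3^k},\ \frac{1}{4^k},\ \frac{3^k}{4^k},\ \frac{1}{5^k},\ \dots
\]
is CF-normal.
\end{cor}

The proofs in \cite{AKS,V} show that there are too few fractions with abnormal digits to affect the concatenation. Strong bounds of this type are now known even for a single denominator $Q$. Heilbronn \cite{Heilbronn} found that the expansion of $a/Q$ has average length about $\frac{12\log2}{\pi^2}\log Q$. David and Shapira \cite{DS} showed that almost all $a$ give this length together with the expected block frequencies, and David, Kim, Mor, and Shapira \cite{DKMS} bounded the number of exceptions by $Q^{1-\eta}$ for a small $\eta>0$. However, no count of exceptions can reach the squares. Among fractions with denominator at most $Q$, those that use only the digits $1$ and $2$ already outnumber the squares.

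For rational $x$, let $\nu_A(x)$ be the number of occurrences of $A$ in the shorter of the two expansions of $x$. We allow $A$ to be empty, in which case $\nu_A(x)$ is the length of the expansion and $\mu(C_A)=1$. Let $\cN(N,q)$ be the set of positive integers up to $N$ that are relatively prime to $q$. Our main result is the following.

\begin{thm}\label{thm:main}
Fix $k\ge1$, $C\ge1$, $\epsilon>0$, and a block $A$. Let $N,Q,q$ be positive integers with $N^{1/C}\le Q\le N^C$ and $q\le N^C$. Then the proportion of $a\in\cN(N,q)$ for which
\[
\left|\nu_A\!\left(\frac{a^k}{Q}\right)-\frac{12\log 2}{\pi^2}\,\mu(C_A)\log\min(Q,N^k)\right|>\epsilon\log N
\]
tends to $0$ as $N\to\infty$, uniformly in $Q$ and $q$.
\end{thm}

The case $N=q=b$, $Q=b^k$ describes $(a/b)^k$ for almost all $a$, with no average over $b$. The theorem also covers the $k$th powers of an initial interval as short as $Q^{1/C}$. For comparison, if $a/b$ is fixed with $a,b>1$ coprime and $k$ varies, then a theorem of Pourchet says that the length of the expansion tends to infinity (see \cite{CZ}). Our method extends to quadratic polynomials in $a/b$ (Remark \ref{rem:quadratic}). It depends on multiplicativity, and we cannot treat general polynomials of higher degree.

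Theorem \ref{thm:main} comes from a statement about lattices. Let $X=\SL_2(\Z)\backslash\SL_2(\R)$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure, and put
\[
\Lambda(x,T)=\left\{\left(s/T,\ T(sx+t)\right):s,t\in\Z\right\}.
\]
This lattice corresponds to the point $x+iT^{-2}$ on the closed horocycle of length $T^2$, and it records the digits of $x$ near the convergents with denominator about $T$. With $k$ fixed, we call a quadruple $(N,q,T,\xi)$ \emph{$\epsilon$-admissible} if $q\le N^{1/\epsilon}$, $N^\epsilon\le T\le N^{1/\epsilon}$, and
\begin{equation}\label{eq:dioph}
|s\xi+t|\ge \frac{N^{\epsilon}}{N^kT}\qquad\text{for all integers $s,t$ with }1\le s\le N^\epsilon T.
\end{equation}
Here $q$ is a positive integer and $N,T,\xi$ are real.

\begin{thm}\label{thm:horocycle}
Fix $k\ge1$, $\epsilon>0$, and a bounded continuous function $f$ on $X$. As $N\to\infty$, uniformly over $\epsilon$-admissible quadruples, we have
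\[
\frac{1}{|\cN(N,q)|}\sum_{n\in\cN(N,q)}f\big(\Lambda(n^k\xi,T)\big)\longrightarrow\int_X f .
\]
\end{thm}

Condition \eqref{eq:dioph} is necessary up to the factors $N^\epsilon$. Indeed, if $|s\xi+t|\le N^{-k-\epsilon}/T$ with $1\le s\le N^{-\epsilon}T$, then every lattice in the sum has a nonzero vector of length $O(N^{-\epsilon})$.

If $\alpha$ has finite irrationality exponent $\tau$, then Theorem \ref{thm:horocycle} shows that the points $n^k\alpha+iN^{-\nu}$, $n\le N$, equidistribute on the modular surface whenever $0<\nu<2k/(\tau-2)$. For algebraic irrational $\alpha$, this allows every $\nu>0$. The following was known for $k=1$.
\begin{itemize}
\item Marklof and Str\"ombergsson \cite{MS} proved equidistribution for each $\nu$ and almost every $\alpha$. For a prescribed $\alpha$ with $\tau=2$ they reached $\nu<64/39$, or $\nu<2$ under the Ramanujan conjecture.
\item Hille \cite{Hille} recently reached $\nu=2$ for all $\alpha$ with $\tau<3$, and deduced that $n^2\alpha$ has Poissonian pair correlation. His theorem also allows congruence covers and certain unbounded test functions, which we do not consider.
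\end{itemize}
For $k\ge2$, Weyl's inequality handles small $\nu$. We know of no earlier result for a prescribed $\alpha$ and large $\nu$.

To prove Theorem \ref{thm:horocycle}, we first need to know that the lattices are not extremely far into the cusp. The estimate that we use holds for all polynomials, and it may be viewed as a weak form, for integer times, of the non-divergence theorem of Kleinbock and Margulis \cite{KM}. The \emph{height} $\hgt\Lambda$ of a lattice is the reciprocal of the length of its shortest nonzero vector.

\begin{thm}\label{thm:poly}
Fix $k,C\ge1$. Let $F$ be a real polynomial of degree at most $k$, and let $1\le T\le N^C$. Suppose that $\hgt\Lambda(F(n_0),T)\le\exp((\log N)^{4/5})$ for at least one positive integer $n_0\le N$. Then
\[
\hgt\Lambda(F(n),T)\le\exp\big((\log N)^{5/6}\big)
\]
for all but $O_{k,C}(N(\log N)^{-1/20})$ positive integers $n\le N$.
\end{thm}

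\subsection{Lattices and bases}

We use the supremum norm on vectors and on matrices. Lattices consist of row vectors, while matrices act on projective lines through column vectors. We have $\Lambda(x,T)=\Z^2B(x,T)$, where
\[
B(x,T)=\begin{pmatrix}1/T&Tx\\0&T\end{pmatrix}.
\]
For $m,M>0$, direct multiplication gives
\begin{equation}\label{eq:identity}
\diag(m^k,1)\,B(x,TM^{k/2})=B(m^kx,T)\,\diag(m^kM^{-k/2},M^{k/2}).
\end{equation}
Given $T$ and $\xi$, we choose for each positive integer $n$ a matrix $\gamma_n\in\SL_2(\Z)$ such that the basis $B_n=\gamma_nB(n^k\xi,T)$ is \emph{reduced}, so that $\|B_n\|\ll\hgt\Lambda(n^k\xi,T)$. We write $\omega_n$ for the first column of $\gamma_n$. For a prime $r$, we put $\Omega_r=\PP(\Z/r^k\Z)$, and we call the image of $\omega_n$ in $\Omega_r$ the \emph{direction} of $n$ at $r$.

\section{An outline of the proof of Theorem \ref{thm:main}}

The number $\nu_A(x)$ is essentially the integral of a bounded function along the trajectory $t\mapsto\Lambda(x,e^t)$. So Theorem \ref{thm:main} follows from Theorem \ref{thm:horocycle} with $\xi=1/Q$ and the ergodic theorem. Most of the work is in Theorem \ref{thm:horocycle}.

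Suppose that $n=wr$, where $r$ is a prime close to $y$. By \eqref{eq:identity}, the lattice $\Lambda(n^k\xi,T)$ is close to a rescaled sublattice of index $r^k$ in $\Lambda(w^k\xi,Ty^{k/2})$. The direction of $w$ at $r$ determines which sublattice occurs. A uniformly random direction would give an equidistributed lattice, so we must show that the directions of a typical $w$ look random as $r$ varies.

For $k=1$, this is the framework of \cite{Hille}. There one observes that $w$ and $w'$ have the same direction at $r$ only if $r$ divides $\det(\omega_w,\omega_{w'})$, and that a nonzero determinant has few prime factors. For $k\ge2$, this argument bounds the chance of a collision by about $r^{-1}$, whereas about $r^{-k}$ would be needed.

We use an amplification argument instead. Suppose that many integers have biased directions, and that a short list of tests is enough to detect the bias. If $n'$ comes from $n$ by replacing two prime factors, then a single integer matrix $h$ carries the direction of $n$ to that of $n'$ at every $r$. We show that these matrices form an expander modulo $r^k$ for most $r$. It follows that when a test $\phi$ detects both $n$ and $n'$, the tests $\phi$ and $\phi\circ h$ give nearly independent evidence about $n$. Combining them multiplies the detected bias by a constant greater than $1$. The list of tests gets longer, but we can repeat the step with larger primes, and there is room for a constant times $\log\log N$ steps. Since the bias is bounded above, it must have been smaller than its trivial bound by a power of $\log N$ at the start. The passage through many scales of primes is similar in spirit to Tao's entropy decrement argument \cite{TaoChowla}.

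Theorem \ref{thm:poly} gives the initial bound on heights that this argument requires. We apply the amplification a bounded number of times to lower the heights, which lets us take $r$ smaller each time. Once $\log r$ is a small enough power of $\log N$, the remaining bias is $o(1)$ and equidistribution follows.

\section{Preliminaries}

\subsection{Conventions}

We write $\cL=\log N$ and $H=\exp(\cL^{5/6})$, and we always assume that $N$ is sufficiently large. Implied constants may depend on $k$ and on the other parameters that are fixed in the statement being proved. The constants named $\delta$, $\kappa$, and $c$ depend only on $k$. A term $o(1)$ tends to $0$ as $N\to\infty$, uniformly in everything that is not fixed. The symbol $\E$ denotes the average over a finite set, and ``almost all'' means all but a proportion $o(1)$.

\subsection{Facts about admissible quadruples}

The proof of Theorem \ref{thm:poly}, given in Section \ref{sec:poly}, is independent of the rest of the paper. We use it through the following lemma.

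\begin{lem}\label{lem:admissible}
Let $(N,q,T,\xi)$ be $\epsilon$-admissible.
\begin{enumerate}
\item If $1\le M\le\exp(\cL^{0.99})$, then $(N/M,q,TM^{k/2},\xi)$ is $\epsilon/2$-admissible.
\item We have $\hgt\Lambda(n^k\xi,T)\le H$ for all but $O(N\cL^{-1/20})$ positive integers $n\le N$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part holds because $M=N^{o(1)}$.

For the second, Dirichlet's theorem gives coprime $s,t$ with $1\le s\le T$ and $|s\xi+t|\le1/T$. Choose a prime $p\ll\cL$ that does not divide $s$. Let $n_0$ be the largest power of $p$ with $Tn_0^k|s\xi+t|\le1$. By \eqref{eq:dioph}, this exists and is at most $N$. The vector $(s/T,\,Tn_0^k(s\xi+t))$ is primitive in $\Lambda(n_0^k\xi,T)$, and its length lies in $[p^{-k},1]$. Any lattice vector that is not parallel to it has length at least $1/2$. Hence $\hgt\Lambda(n_0^k\xi,T)\le p^k$, and Theorem \ref{thm:poly} applies.
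\end{proof}

\subsection{Facts about prime factors}

Let $q\le N^{O(1)}$ and $\cN=\cN(N,q)$. We have $|\cN(x,q)|=x\varphi(q)/q+O(N^{o(1)})$, and in particular $|\cN|\gg N/\log\cL$. If $d$ is relatively prime to $q$, then
\begin{equation}\label{eq:multiples}
\#\{n\in\cN:d\mid n\}=|\cN(N/d,q)|=|\cN|/d+O(N^{o(1)}).
\end{equation}
The $O(\cL)$ primes that divide $q$ are negligible in all the ranges of primes used below.

The next lemma is the usual application of the Tur\'an--Kubilius inequality, as in \cite{Katai}.

\begin{lem}\label{lem:one prime}
Fix $0<\alpha<\beta<1$ and put $\rho=1/\log\cL$. Let $y$ run over the powers of $1+\rho$ with $\cL^\alpha\le\log y\le\cL^\beta$, and let $\cR_y$ be the set of primes in $(y,(1+\rho)y]$ that do not divide $q$. Then $|\cR_y|\ge y^{9/10}$, and every function $F$ on the positive integers with $|F|\le1$ satisfies
\[
\E_{n\in\cN}F(n)\le\max_y\ \E_{w\in\cN(N/y,q)}\,\E_{r\in\cR_y}F(wr)+o(1).
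\]
\end{lem}

\begin{proof}
The first claim follows from the prime number theorem. Let $D(n)$ count the prime factors of $n$ in $\bigcup_y\cR_y$, and let $\Sigma\sim(\beta-\alpha)\log\cL$ be the sum of the reciprocals of all the primes in this union. By \eqref{eq:multiples}, we have $\E_{n\in\cN}(D(n)-\Sigma)^2\ll\Sigma$. Therefore
\[
\E_{n\in\cN}F(n)=\frac1\Sigma\E_{n\in\cN}D(n)F(n)+o(1)=\frac1\Sigma\sum_y\sum_{r\in\cR_y}\frac1r\,\E_{w\in\cN(N/r,q)}F(wr)+o(1).
\]
Replacing $N/r$ by $N/y$, and $1/r$ by its average over $\cR_y$, costs $o(1)$. What remains is a convex combination of the averages in the statement.
\end{proof}

We say that $n$ is \emph{eligible at $V$} if it has a prime factor in $(V,V^2]$ and a prime factor in $(V^4,V^8]$.

\begin{lem}\label{lem:eligible}
Suppose that $\cL^{0.9}\le\log V_i\le\cL^{0.98}$ for $1\le i\le I$, that $V_{i+1}\ge V_i^8$, and that $I\to\infty$. Then almost all $n\in\cN$ are eligible at $I/5$ or more of the $V_i$.
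\end{lem}

\begin{proof}
The $2I$ intervals involved are disjoint. Choose any $j\le4$ of them. By \eqref{eq:multiples}, the fundamental lemma of the sieve \cite{HR}, and Mertens' theorem, the proportion of $n\in\cN$ with no prime factor in the chosen intervals is $2^{-j}+o(1)$. So eligibility at one $V_i$ has probability $1/4+o(1)$, and eligibility at two has probability $1/16+o(1)$. Now apply Chebyshev's inequality.
\end{proof}

\subsection{Facts about sublattices}

For $B\in\SL_2(\R)$ and $x\in\Omega_r$, let
\[
\Lambda_r(B,x)=r^{-k/2}\{vB:v\in\Z^2,\ vx\equiv0\bmod r^k\}\in X.
\]
Up to scaling, these are the sublattices of $\Z^2B$ with cyclic quotient of order $r^k$. Averaging over them defines a Hecke operator $\mathcal{T}$, whose norm on the functions of mean zero in $L^2(X)$ is $O_k(r^{-1/4})$; see \cite{COU}.

\begin{lem}\label{lem:Hecke}
Suppose that $r$ is large and $\|B\|\le r^{1/30}$.
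\begin{enumerate}
\item If $f\in C_c^\infty(X)$, then $\E_{x\in\Omega_r}f(\Lambda_r(B,x))=\int_Xf+O_f(r^{-1/10})$.
\item If $Y\ge1$, then the proportion of $x\in\Omega_r$ with $\hgt\Lambda_r(B,x)\ge Y$ is $O(Y^{-2}+r^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part is standard; compare \cite[Lemma 3.2]{Hille}. The injectivity radius of $X$ at $\Z^2B$ is $\gg\|B\|^{-2}$, so the ball of radius $r^{-1/10}$ about this point has measure $\gg r^{-3/10}$. Since $\mathcal T$ commutes with right translations, $\mathcal Tf$ varies by $O_f(r^{-1/10})$ on the ball. By the Cauchy--Schwarz inequality, its mean on the ball is $\int_Xf+O_f(r^{3/20-1/4})$.

For the second part, a shortest vector of $\Lambda_r(B,x)$ has the form $r^{j-k/2}vB$ with $v\in\Z^2$ primitive and $0\le j\le k$. If its length is at most $1/Y$, then $j<k$, because $|vB|\gg\|B\|^{-1}$. A given pair $(j,v)$ occurs for a proportion at most $r^{j-k}$ of the $x$. A unimodular lattice has $O(1+R^2)$ primitive vectors of length at most $R$. So the proportion in question is
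\[
\ll\sum_{0\le j<k}r^{j-k}\left(1+r^{k-2j}Y^{-2}\right)\ll r^{-1}+Y^{-2}.\qedhere
\]
\end{proof}

\subsection{Expansion modulo prime powers}

A \emph{$K$-approximate group} is a finite symmetric set $S$ containing $1$ such that $S^2$ is covered by $K$ left translates of $S$. We need two published results.
\begin{itemize}
\item The weighted Balog--Szemer\'edi--Gowers lemma \cite[\S1.4]{TaoBook}: if $\sigma$ is a symmetric probability measure on a finite group, $K\ge2$, and $\|\sigma*\sigma\|_{\ell^2}>\|\sigma\|_{\ell^2}/K$, then there is a $K^{O(1)}$-approximate group $S$ with $|S|\le K^{O(1)}\|\sigma\|_{\ell^2}^{-2}$ and $\sigma(gS)\ge K^{-O(1)}$ for some $g$.
\item Helfgott's theorem \cite{Helfgott}, in the form given in \cite{Kowalski}: there is an absolute constant $c_0>0$ such that every symmetric generating set $S\ni1$ of $\SL_2(\F_r)$ satisfies $S^3=\SL_2(\F_r)$ or $|S^3|\ge|S|^{1+c_0}$.
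\end{itemize}
We combine them by the method of Bourgain and Gamburd \cite{BG}. Lifting arguments like the next one appear in \cite{BV}. Put $G=\SL_2(\Z/r^k\Z)$.

\begin{lem}\label{lem:lifting}
Let $r\ge5$. If $S\subset G$ is symmetric, contains $1$, and maps onto $\SL_2(\F_r)$, then $S^{O_k(1)}=G$.
\end{lem}

\begin{proof}
Assume that $k\ge2$, and let $G_l$ be the kernel of reduction modulo $r^l$. For $1\le l<k$, the map $1+r^lZ\mapsto Z$ identifies $G_l/G_{l+1}$ with $\mathfrak{sl}_2(\F_r)$.

Suppose that $S^t$ contains an element of $G_l$ representing some $Z\ne0$. After conjugating by an element of $S$, we may assume that the lower left entry $z$ of $Z$ is nonzero. With $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, we have
\[
(\Ad(1+ae)-1)(\Ad(1+e)-1)Z=-2aze.
\]
So $S^{O(t)}$ represents the whole line $\F_re$. Three conjugates of this line span $\mathfrak{sl}_2(\F_r)$, so $S^{O(t)}$ represents all of $G_l/G_{l+1}$.

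It remains to find such an element for each $l$. If $S^3\cap G_1\subset G_2$, then $S$ modulo $r^2$ is a group that maps isomorphically onto $\SL_2(\F_r)$. This is impossible, because any $u\equiv1+e\pmod r$ satisfies $u^r\equiv1+re\not\equiv1\pmod{r^2}$. This settles $l=1$. The commutator of $1+rY$ and $1+r^lZ$ represents $[Y,Z]$ in $G_{l+1}/G_{l+2}$, so the remaining cases follow by induction.
\end{proof}

For a probability measure $\sigma$ on $\mathrm{GL}_2(\Z/r^k\Z)$, let $\varrho(\sigma)$ be the norm of the operator $\psi\mapsto\sum_g\sigma(g)\,\psi\circ g$ on the functions of mean zero in $L^2(\Omega_r)$.

\begin{prop}\label{prop:expansion}
There is $\delta\in(0,1/4)$ such that the following holds for all large primes $r$. If
\begin{equation}\label{eq:nonconcentration}
\sigma\{g:gz=z'\}\le r^{-1/10}\qquad\text{for all }z,z'\in\PP(\overline{\F}_r),
\end{equation}
then $\varrho(\sigma)\le r^{-\delta}$.
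\end{prop}

\begin{proof}
Fix a non-square unit $u$. Up to scalars, every invertible matrix lies in $G$ or in $\diag(u,1)G$. Split $\sigma$ accordingly. A part of mass at most $r^{-1/20}$ contributes at most $r^{-1/20}$ to the norm, and any other part can be normalized and translated into $G$. So it suffices to treat measures on $G$ that satisfy \eqref{eq:nonconcentration} with $r^{-1/20}$ in place of $r^{-1/10}$.

Let $\check\sigma(g)=\sigma(g^{-1})$, and put $\sigma_0=\check\sigma*\sigma$ and $\sigma_{j+1}=\sigma_j*\sigma_j$. Each $\sigma_j$ is an average of translates of $\sigma$, so it satisfies the same bound. By Dickson's classification, a proper subgroup of $\SL_2(\F_r)$ has a subgroup of index at most $120$ that fixes a point of $\PP(\overline\F_r)$. Hence $\sigma_j$ gives mass $O(r^{-1/20})$ to each coset of a proper subgroup modulo $r$.

Let $K=r^\eta$, where $\eta>0$ is small in terms of $k$. Since $|G|^{-1/2}\le\|\sigma_j\|_{\ell^2}\le1$, there is $j\le2k/\eta$ with $\|\sigma_{j+1}\|_{\ell^2}>\|\sigma_j\|_{\ell^2}/K$. Let $S$ be the approximate group attached to $\sigma_j$ above. Its image $\overline S$ modulo $r$ generates $\SL_2(\F_r)$, has at least $r^{1/30}$ elements, and satisfies $|\overline S^3|\le K^{O(1)}|\overline S|$. Helfgott's theorem gives $\overline S^3=\SL_2(\F_r)$, and Lemma \ref{lem:lifting} gives $S^{O_k(1)}=G$. Thus $|G|\le K^{O_k(1)}|S|$, and so $|G|\,\|\sigma_j\|_{\ell^2}^2\le r^{1/2}$.

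Let $\pi$ be a nontrivial irreducible representation of $G$. Then $\pi(1+e)$ has an eigenvalue $\zeta\ne1$. Conjugating by diagonal matrices shows that $\zeta^{a^2}$ is an eigenvalue for every unit $a$, so $\dim\pi\ge(r-1)/2$. Plancherel's formula now gives
\[
\|\pi(\sigma)\|_{\mathrm{op}}^{2^{j+2}}=\|\pi(\sigma_j)\|_{\mathrm{op}}^2\le\frac{|G|\,\|\sigma_j\|^2_{\ell^2}}{\dim\pi}\ll r^{-1/2}.
\]
As $G$ acts transitively on $\Omega_r$, this proves the proposition.
\end{proof}

\section{Directions and tests}\label{sec:tests}

Throughout this section, $(N,q,T,\xi)$ is $\epsilon$-admissible and $\cN=\cN(N,q)$. We take $y$ with
\[
(\log\cL)^2\le\log y\le\cL^{0.9},
\]
and we let $\cR$ be a set of at least $y^{9/10}$ primes in $(y,2y]$.

\subsection{Replacing two prime factors}\label{sec:replacing}

Let $P\ge\exp(\cL^{0.91})$ and $P'\ge P^2$, and suppose that $M=PP'$ is at most $\exp(\cL^{0.99})$. Put $T'=TM^{k/2}$, and fix a positive integer $w$ with
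\begin{equation}\label{eq:good base}
\hgt\Lambda(w^k\xi,T')\le H.
\end{equation}
Choose $\gamma\in\SL_2(\Z)$ so that $B=\gamma B(w^k\xi,T')$ is reduced, and let $\omega$ be the first column of $\gamma$. The first column of $B$ is $\omega/T'$, so
\begin{equation}\label{eq:omega size}
T'/H\ll|\omega|\ll T'H.
\end{equation}
Let $\cM$ be the set of products $m=pp'$ of primes $p\in(P,2P]$ and $p'\in(P',2P']$ for which $\hgt\Lambda((wm)^k\xi,T)\le H$. For $m\in\cM$, put
\[
g_m=\gamma_{wm}\diag(m^k,1)\gamma^{-1}.
\]
By \eqref{eq:identity}, we have $g_mB=B_{wm}\diag(m^kM^{-k/2},M^{k/2})$. Hence
\begin{equation}\label{eq:gm}
\|g_m\|\ll H^2M^{k/2},\qquad\det g_m=m^k,\qquad g_m\omega=m^k\omega_{wm}.
\end{equation}
Each $g_m$ has relatively prime integer entries, so no two of them are proportional.

\begin{lem}\label{lem:Borel}
For any $z,z'\in\PP(\overline{\mathbb Q})$, there are $O(\cL P')$ elements $m\in\cM$ with $g_mz=z'$.
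\end{lem}

\begin{proof}
Call such an $m$ a solution. We may assume that there are two solutions $m_1,m_2$. The fixed points of a non-scalar integer matrix $h$ are the zeros of a nonzero integral binary quadratic form with coefficients $O(\|h\|)$. Applying this to $\adj(g_{m_1})g_{m_2}$ and $g_{m_2}\adj(g_{m_1})$, we see that $z$ and $z'$ are zeros of such forms with coefficients $O(H^4M^k)$, which is $N^{o(1)}$.

First suppose that $z$, and hence $z'$, is irrational. Let $f$ and $f'$ be the primitive integral quadratic forms that vanish at $z$ and $z'$, and let $D$ and $D'$ be their discriminants. For a solution $m$, we have $f'\circ g_m=\lambda f$ with $\lambda\in\Z$, and so $m^{2k}D'=\lambda^2D$. Evaluating the two forms at $\omega$ gives $m^{2k}f'(\omega_{wm})=\lambda f(\omega)$. Eliminating $\lambda$, we get
\[
m^{2k}Df'(\omega_{wm})^2=D'f(\omega)^2.
\]
The right-hand side is a nonzero integer of size $N^{O(1)}$ that does not depend on $m$. So there are $O(\cL)$ choices for $p$.

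Now suppose that $z$ and $z'$ are rational, and represent them by primitive integer vectors. Since $|z|\le N^{o(1)}$, \eqref{eq:omega size} shows that $\Delta=\det(z,\omega)$ is a nonzero integer of size $N^{O(1)}$. Only $O(\cL P')$ elements of $\cM$ share a factor with $\Delta$, so we may assume that some solution $m$ is relatively prime to $\Delta$. Write $g_mz=\lambda z'$ with $\lambda\in\Z$. By \eqref{eq:gm},
\[
m^kz=\lambda\adj(g_m)z'\qquad\text{and}\qquad\Delta=\lambda\det(z',\omega_{wm}).
\]
So $\lambda$ divides both $m^k$ and $\Delta$, and $\lambda=\pm1$. The first equation then gives
\[
|z'|\gg M^{k/2}H^{-2}\ge P^{3k/2}H^{-2}.
\]
Suppose that two distinct solutions $m_1=p_1p'$ and $m_2=p_2p'$ share their larger prime. Then
\[
p_1^k\,g_{m_2}g_{m_1}^{-1}=\gamma_{wm_2}\diag(p_2^k,p_1^k)\gamma_{wm_1}^{-1}
\]
is a non-scalar integer matrix of norm $O(H^4P^k)$ that has $z'$ as an eigenvector. This forces $|z'|\ll H^4P^k$, a contradiction because $H=P^{o(1)}$. So there is at most one solution for each $p'$.
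\end{proof}

\begin{lem}\label{lem:fiber}
Let $\cF\subset\cM$ satisfy $|\cF|\ge P^{1/2}P'$. For $r\in\cR$, let $\sigma_r$ be the distribution of $g_m$ modulo $r^k$ when $m$ is uniform in $\cF$. Then $\E_{r\in\cR}\,\varrho(\sigma_r)\le2y^{-\delta}$.
\end{lem}

\begin{proof}
The matrices $g_m$ are invertible modulo $r$, since $r<P$. Choose $m_1,m_2,m_3$ uniformly and independently from $\cF$, and put
\[
h_2=\adj(g_{m_1})g_{m_2},\qquad h_3=\adj(g_{m_1})g_{m_3},\qquad\Theta=\det(h_2h_3-h_3h_2).
\]
Over an algebraically closed field, $\Theta$ vanishes exactly when $h_2$ and $h_3$ have a common eigenvector, as one sees by putting $h_2$ in Jordan form. If $m_1\ne m_2$, then $h_2$ fixes at most two points $z\in\PP(\overline{\mathbb Q})$, and $h_3$ fixes $z$ only if $g_{m_3}z=g_{m_1}z$. By Lemma \ref{lem:Borel}, the probability that $\Theta=0$ is therefore $O(\cL P^{-1/2})$, which is at most $1/y$.

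A nonzero value of $\Theta$ has $O(\cL)$ prime factors. So the probability that $r\mid\Theta$, averaged over $r\in\cR$, is at most $y^{-4/5}$. If $\sigma_r$ violates \eqref{eq:nonconcentration}, then this probability is at least $r^{-3/10}$. Thus \eqref{eq:nonconcentration} fails for a proportion $O(y^{-1/2})$ of the primes $r\in\cR$. We use $\varrho(\sigma_r)\le1$ for these primes and Proposition \ref{prop:expansion} for the others.
\end{proof}

\subsection{Amplifying a bias}

A \emph{test} is a family $\phi=(\phi_r)_{r\in\cR}$ of functions $\phi_r:\Omega_r\to(0,\infty)$, each of mean at most $1$. The \emph{score} of $n$ under $\phi$ is
\[
S(\phi,n)=\E_{r\in\cR}\log\phi_r(\omega_n).
\]
Since $\phi_r\le|\Omega_r|\le y^{2k}$, every score is at most $2k\log y$.

\begin{prop}\label{prop:key}
There is $c\in(0,1/100)$ with the following property. If $\mathcal C$ is a collection of at most $\exp(\cL^{0.9})$ tests, then almost all $n\in\cN$ satisfy
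\[
S(\phi,n)<\cL^{-c}\log y\qquad\text{for every }\phi\in\mathcal C.
\]
The proportion of exceptions is $o(1)$ uniformly in the $\epsilon$-admissible quadruple and in $y$, $\cR$, and $\mathcal C$.
\end{prop}

\begin{proof}
Put $\kappa=\delta/(4k)$. Let $V_1$ be a power of $2$ with $\log V_1\sim\cL^{0.92}$, let $V_{i+1}=V_i^{420k}$, and let $I$ be the largest index with $\log V_I\le\cL^{0.98}$. Then $I\asymp_k\log\cL$, so we can choose $c$ such that
\[
(1+\kappa/2)^{I/5}\ge\cL^{2c}.
\]
Put $t_j=(1+\kappa/2)^j\cL^{-c}\log y$. A \emph{label} for $n$ is a pair $(\phi,j)$, where $\phi$ is a test with $S(\phi,n)\ge t_j$.

Let $\mathcal E$ be the set of exceptions to the proposition, and give each $n\in\mathcal E$ a label $(\phi,0)$ with $\phi\in\mathcal C$. We will perform $I$ steps. In step $i$ we discard $O(N\cL^{-1/20})$ elements of $\mathcal E$. Each remaining element that is eligible at $V_i$ then receives a new label, with $j$ increased by $1$, while the others keep their labels. At the start of step $i$ there will be at most $V_i^{1/10}$ different labels in use. This is true for $i=1$.

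\emph{Discarding.} Write $V=V_i$. For each remaining $n$ that is eligible at $V$, fix one factorization $n=wpp'$ with primes $p\in(V,V^2]$ and $p'\in(V^4,V^8]$. Let $P,P'$ be the powers of $2$ with $p\in(P,2P]$ and $p'\in(P',2P']$, and put $M=PP'$. Then $P\ge V$, $P'\ge P^2$, and $M\le V^{10}$, so these parameters satisfy the size conditions of Section \ref{sec:replacing}.

We first discard $n$ if $\hgt\Lambda(n^k\xi,T)>H$ or if \eqref{eq:good base} fails. By Lemma \ref{lem:admissible}, the first condition removes $O(N\cL^{-1/20})$ integers. By both parts of the same lemma, the second removes
\[
\ll\sum_{p,p'}\frac{N}{pp'}\,\cL^{-1/20}\ll N\cL^{-1/20}.
\]
Next we sort the remaining eligible integers into classes according to $w$, $P$, $P'$, and the label, and we discard every class with fewer than $P^{1/2}P'$ elements. There are at most $\cL^2$ pairs $(P,P')$, and for each of them we lose at most
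\[
\frac{N}{PP'}\cdot V^{1/10}\cdot P^{1/2}P'\le NV^{-2/5}
\]
integers. This is also acceptable.

\emph{Relabeling.} A surviving class has the form $w\cF$, with $\cF$ as in Lemma \ref{lem:fiber}. Let $(\phi,j)$ be its label, and put $\psi_r=\phi_r^{(1+\kappa)/2}$. Then
\[
\E_{x\in\Omega_r}\psi_r(x)\le1\qquad\text{and}\qquad\E_{x\in\Omega_r}\psi_r(x)^2\le|\Omega_r|^\kappa\le y^{\delta/2}.
\]
Fix $m\in\cF$. For $m'\in\cF$, let $h=g_{m'}\adj(g_m)$ and
\[
Z_r(h)=\E_{x\in\Omega_r}\psi_r(x)\psi_r(hx)=\E_{x\in\Omega_r}\psi_r(g_mx)\psi_r(g_{m'}x).
\]
Splitting $\psi_r$ into its mean and a function of mean zero, we find that
\[
\E_{m'\in\cF}Z_r(h)\le1+\varrho(\sigma_r)\,y^{\delta/2}.
\]
By Lemma \ref{lem:fiber}, we can therefore choose $m'\in\cF$ with $\E_{r\in\cR}Z_r(h)\le1+2y^{-\delta/2}$. Define a new test by
\[
\phi'_r(x)=\frac{\psi_r(x)\psi_r(hx)}{Z_r(h)}.
\]
By \eqref{eq:gm}, the matrix $h$ maps the direction of $wm$ to the direction of $wm'$ at every $r\in\cR$. Both integers began this step with the label $(\phi,j)$. By Jensen's inequality,
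\begin{align*}
S(\phi',wm)&=\frac{1+\kappa}{2}\big(S(\phi,wm)+S(\phi,wm')\big)-\E_{r\in\cR}\log Z_r(h)\\
&\ge(1+\kappa)t_j-2y^{-\delta/2}\ge t_{j+1},
\end{align*}
where the last inequality uses $\log y\ge(\log\cL)^2$. We give $wm$ the label $(\phi',j+1)$.

The new label depends only on the old label and on the integer matrix $h$. Since $\|h\|\ll H^4V^{10k}$, there are at most $V^{41k}$ possibilities for $h$. So at most $V^{42k}=V_{i+1}^{1/10}$ labels are now in use, which completes step $i$.

\emph{Conclusion.} Suppose that $n\in\mathcal E$ is never discarded and is eligible at $I/5$ or more of the $V_i$. Then its final label gives it a score of at least $\cL^c\log y$, which exceeds the maximum $2k\log y$. So no such $n$ exists, and Lemma \ref{lem:eligible} gives
\[
|\mathcal E|\le O(IN\cL^{-1/20})+o(|\cN|)=o(|\cN|).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

In this section we assume Theorem \ref{thm:horocycle}, which is proved in Section \ref{sec:horocycle}. By the portmanteau theorem, its conclusion extends to bounded measurable functions that are continuous almost everywhere.

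\subsection{Counting blocks along a trajectory}

Let $I_A$ be the interior of $C_A$. For $\Lambda\in X$, let $f_A(\Lambda)$ be the number of ordered bases $(u,v),(u',v')$ of $\Lambda$ with
\[
1\le u<e,\qquad 0<u'<u,\qquad -v/v'\in I_A.
\]
Such a basis satisfies $u|v'|+u'|v|=1$ and $|v|<|v'|$. So these conditions define a bounded set of matrices of determinant $\pm1$, whose boundary has measure zero. It follows that $f_A$ is bounded and continuous almost everywhere.

Let $q_i$ be the denominators of the convergents of $x$. By the classical characterization of consecutive convergents \cite[Theorem 172]{HW}, for $T\ge2$ we have
\[
f_A(\Lambda(x,T))=\#\{i:T\le q_i<eT,\ [a_{i+1},a_{i+2},\dots]\in I_A\}.
\]
Recall also that $q_{i+2}\ge2q_i$. Thus, for $1\le t_1\le t_2$,
\begin{equation}\label{eq:integral}
\int_{t_1}^{t_2}f_A(\Lambda(x,e^t))\,dt=\#\{i:e^{t_1}\le q_i\le e^{t_2},\ a_{i+1}a_{i+2}\dots\text{ begins with }A\}+O(1).
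\end{equation}

To find the mean of $f_A$, use $\alpha=-v/v'$ as a variable in place of $x$. Summing over the two signs of the determinant gives
\[
\int_0^1f_A(\Lambda(x,T))\,dx=2\sum_{T\le s<eT}\ \sum_{\substack{0<s'<s\\(s,s')=1}}\int_{I_A}\frac{d\alpha}{(s+\alpha s')^2}.
\]
Long closed horocycles equidistribute, so letting $T\to\infty$ we get
\begin{equation}\label{eq:mean}
\int_Xf_A=\frac{12}{\pi^2}\int_{I_A}\int_0^1\frac{d\beta\,d\alpha}{(1+\alpha\beta)^2}=\frac{12\log2}{\pi^2}\,\mu(C_A).
\end{equation}

For $\tau>0$, define
\[
\Phi_\tau(\Lambda)=\left|\frac1\tau\int_0^\tau f_A\big(\Lambda\diag(e^{-t},e^t)\big)\,dt-\int_Xf_A\right|.
\]
This function is bounded, and it is continuous almost everywhere by Fubini's theorem. Since the diagonal flow is ergodic, $\int_X\Phi_\tau\to0$ as $\tau\to\infty$.

\subsection{Completing the proof}

Fix a small $\eta<1/(4C)$, and then fix $\tau$ with $\int_X\Phi_\tau<\eta$. Put
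\[
T_0=\max(1,Q/N^k),\qquad t_1=\log T_0+2\eta\cL,\qquad t_2=\log Q-2\eta\cL,
\]
so that $t_2-t_1=\log\min(Q,N^k)-4\eta\cL$.

Suppose that $t_1\le\log T\le t_2$. Every positive integer $s\le N^\eta T$ is less than $Q$, so $s/Q$ is at distance at least $1/Q\ge N^{\eta-k}/T$ from the integers. Hence $(N,q,T,1/Q)$ is $\eta$-admissible. By Theorem \ref{thm:horocycle}, uniformly in this range of $T$,
\begin{equation}\label{eq:Phi}
\E_{a\in\cN(N,q)}\Phi_\tau\big(\Lambda(a^k/Q,T)\big)\le\eta+o(1).
\end{equation}

Let $x=a^k/Q$ with $a\le N$. All of the denominators $q_i$ with $i\ge1$ lie in $[T_0/2,Q]$, so only $O(\eta\cL)$ of them lie outside $[e^{t_1},e^{t_2}]$. Since $\Lambda(x,T)\diag(e^{-t},e^t)=\Lambda(x,Te^t)$, \eqref{eq:integral} gives
\[
\left|\nu_A(x)-\log\min(Q,N^k)\int_Xf_A\right|\le\int_{t_1}^{t_2}\Phi_\tau(\Lambda(x,e^t))\,dt+O(\eta\cL+\tau).
\]
By \eqref{eq:Phi}, the right-hand side has average $O(\eta\cL)$ over $a\in\cN(N,q)$ once $N$ is large, with an implied constant independent of $\eta$. As $\eta$ can be taken arbitrarily small, the theorem follows from \eqref{eq:mean} and Markov's inequality. \qed

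\begin{proof}[Proof of Corollary \ref{cor:main}]
Each of the $\varphi(b)$ fractions with denominator $b^k$ has $O(\log b)$ digits. By Theorem \ref{thm:main} with $N=q=b$ and $Q=b^k$, their expansions contain
\[
\left(\frac{12\log2}{\pi^2}\,\mu(C_A)+o(1)\right)k\varphi(b)\log b
\]
occurrences of $A$ in total. The case of the empty block gives their total length. Occurrences that straddle two expansions contribute $O(1)$ per fraction, and so does the choice between the two expansions of a rational. Finally, an unfinished group with denominator $b^k$ contributes $O(b\log b)$ digits, while the preceding groups contribute $\gg b^2\log b$. So $A$ has limiting frequency $\mu(C_A)$.
\end{proof}

\begin{rem}\label{rem:quadratic}
Let $F$ be a fixed quadratic polynomial with rational coefficients. Then for all but $o(b)$ positive integers $a\le b$, we have
\[
\nu_A(F(a/b))=\left(\frac{24\log2}{\pi^2}\,\mu(C_A)+o(1)\right)\log b.
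\]
To see this, complete the square to write $F(a/b)=(un^2/b^2+v)/d$, where $n=|Da+Eb|$ and $u,v,d,D,E$ are fixed integers with $u\ne0$ and $d,D>0$. Here $n\le N=(D+|E|)b$, and each $n$ comes from at most two values of $a$. A sublattice of index $d$ in $\Lambda(F(a/b),T)$ is the image under $\diag(d/u,1)$ of a sublattice of index $|u|$ in $\Lambda(n^2/b^2,T)$. For $\Lambda\in X$, let $\Psi_\tau(\Lambda)$ be the sum of $\Phi_\tau$ over the boundedly many lattices that are related to $\Lambda$ in this way. Then $\int_X\Psi_\tau\ll_F\int_X\Phi_\tau$, and the proof above applies with $\Psi_\tau$ in place of $\Phi_\tau$ in \eqref{eq:Phi}.
\end{rem}

\section{Proof of Theorem \ref{thm:horocycle}}\label{sec:horocycle}

\subsection{Initial set-up}

For $\theta>0$, consider the following statement.
\begin{quote}
$\mathrm H(\theta)$: For every $\epsilon>0$, uniformly over $\epsilon$-admissible quadruples, almost all $n\in\cN(N,q)$ satisfy $\hgt\Lambda(n^k\xi,T)\le\exp(\cL^\theta)$.
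\end{quote}
Lemma \ref{lem:admissible} gives $\mathrm H(5/6)$.

Suppose that $\mathrm H(\theta)$ holds for some $\theta\in[c/2,5/6]$, and let $(N,q,T,\xi)$ be $\epsilon$-admissible. Take $y$ and $\cR=\cR_y$ as in Lemma \ref{lem:one prime}, with
\[
\alpha=\theta+c/8,\qquad\beta=\theta+c/4<0.9.
\]
The quadruple $(N/y,q,Ty^{k/2},\xi)$ is $\epsilon/2$-admissible. For the rest of this section, $\gamma_w$, $B_w$, $\omega_w$, and scores all refer to this new quadruple.

The rows of $\diag(r^k,1)B(w^k\xi,Ty^{k/2})$ generate the lattice of vectors $vB_w$ with $v\in\Z^2$ and $r^k\mid v\omega_w$. So \eqref{eq:identity} gives
\[
\Lambda((wr)^k\xi,T)=\Lambda_r(B_w,\omega_w)\diag\big((y/r)^{k/2},(r/y)^{k/2}\big).
\]
Let $\mathcal B$ be a $1/y$-dense subset of $\{B\in\SL_2(\R):\|B\|\le y^{1/30}\}$ with $y^{O(1)}$ elements. By $\mathrm H(\theta)$, and because $\alpha>\theta$, almost all $w\in\cN(N/y,q)$ have $\|B_w\|\le y^{1/30}$. For each such $w$ there is $B\in\mathcal B$ such that, for all $r\in\cR$,
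\begin{equation}\label{eq:approx}
\Lambda((wr)^k\xi,T)=\Lambda_r(B,\omega_w)\,g_{w,r},\qquad\text{where }\|g_{w,r}-1\|=o(1).
\end{equation}

Suppose now that we attach a test $\phi^B$ to each $B\in\mathcal B$. Proposition \ref{prop:key} applies to this collection. It shows that almost all $w\in\cN(N/y,q)$ satisfy
\begin{equation}\label{eq:score}
S(\phi^B,w)\le2\cL^{\theta-3c/4}\qquad\text{for every }B\in\mathcal B.
\end{equation}
In particular, this holds for the matrix $B$ in \eqref{eq:approx}. These statements are uniform in $y$. We will use them with two different choices of tests.

\subsection{Lowering the heights}

Suppose that $\theta>c/2$, and put $Y=\exp(\cL^{\theta-c/2})$. Let $W_r^B$ be the set of $x\in\Omega_r$ with $\hgt\Lambda_r(B,x)\ge Y/2$. By Lemma \ref{lem:Hecke}, this set has density at most $1/Y$. So
\[
\phi_r^B=\tfrac12\big(1+Y\cdot\mathbf 1_{W_r^B}\big)
\]
defines a test. Let $w$ satisfy \eqref{eq:approx} and \eqref{eq:score}, and let $\lambda$ be the proportion of $r\in\cR$ with $\hgt\Lambda((wr)^k\xi,T)>Y$. For each such $r$ we have $\omega_w\in W_r^B$. Hence
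\[
\lambda\,\cL^{\theta-c/2}-\log2\le S(\phi^B,w)\le2\cL^{\theta-3c/4},
\]
and so $\lambda=o(1)$. Lemma \ref{lem:one prime} now gives $\mathrm H(\theta-c/2)$.

Starting from $\theta=5/6$, a bounded number of repetitions gives $\mathrm H(\theta)$ for some $\theta\in(0,c/2]$. In particular, $\mathrm H(c/2)$ holds.

\subsection{Equidistribution}

Now take $\theta=c/2$, so that the right-hand side of \eqref{eq:score} is $o(1)$. It suffices to prove the theorem for real-valued $f\in C_c^\infty(X)$ with $|f|\le1/2$. Put $f_0=f-\int_Xf$, fix $\eta\in(0,1/2)$, and define tests by
\[
\phi_r^B(x)=\frac{1+\eta f_0(\Lambda_r(B,x))}{1+\eta\,\E_{x'\in\Omega_r}f_0(\Lambda_r(B,x'))}.
\]
By Lemma \ref{lem:Hecke}, the denominator is $1+o(1)$. We have $\log(1+u)\ge u-u^2$ for $|u|\le1/2$, and $f_0$ is uniformly continuous. So every $w$ that satisfies \eqref{eq:approx} and \eqref{eq:score} also satisfies
\[
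\eta\,\E_{r\in\cR}f_0\big(\Lambda((wr)^k\xi,T)\big)-\eta^2\le S(\phi^B,w)+o(1)\le o(1).
\]
By Lemma \ref{lem:one prime}, it follows that
\[
\E_{n\in\cN(N,q)}f_0\big(\Lambda(n^k\xi,T)\big)\le\eta+o(1).
\]
The same bound holds for $-f_0$. Since $\eta$ is arbitrary, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:poly}}\label{sec:poly}

The main point is that short vectors at several values of a polynomial can be combined to give a short vector at one more value.

\begin{lem}\label{lem:interpolation}
Let $F$ be a real polynomial of degree at most $k$, and let $T\ge1$. Let $i_1,\dots,i_K$ be distinct integers in $[1,Y]$, where $K>k$. If $\hgt\Lambda(F(i_j),T)\ge R>1$ for every $j$, then
\[
\hgt\Lambda(F(0),T)\ge\frac RW,\qquad\text{where }W=KY^{K^2}(KTY^k)^{k/(K-k)}.
\]
\end{lem}

\begin{proof}
For each $j$, choose a nonzero lattice vector $v_j=(s_j/T,\ T(s_jF(i_j)+t_j))$ of length at most $1/R$. Then $0<|s_j|\le T$. By Siegel's lemma, there are integers $c_j$, not all zero, with $|c_j|\le(KTY^k)^{k/(K-k)}$, such that the sums
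\[
m_l=\sum_{j=1}^Kc_js_ji_j^{\,l}\qquad(l\in\Z)
\]
vanish for $1\le l\le k$. Since a Vandermonde matrix is invertible, $m_0,m_{-1},\dots,m_{1-K}$ do not all vanish. Let $u\in[0,K)$ be the least integer with $m_{-u}\ne0$. Then $m_l=0$ for $-u<l\le k$, and therefore
\[
\sum_{j=1}^Kc_js_ji_j^{-u}F(i_j)=m_{-u}F(0).
\]
Put $D=(i_1\cdots i_K)^u$. The numbers $d_j=Dc_ji_j^{-u}$ are integers with $\sum_j|d_j|\le W$. With $s=Dm_{-u}=\sum_jd_js_j$ and $t=\sum_jd_jt_j$, we have
\[
\sum_{j=1}^Kd_jv_j=\big(s/T,\ T(sF(0)+t)\big).
\]
This is a vector of $\Lambda(F(0),T)$ of length at most $W/R$, and it is nonzero because $s\ne0$.
\end{proof}

We now prove the theorem. Call a positive integer $n\le N$ exceptional if $\hgt\Lambda(F(n),T)>H$. Take
\[
K=\lceil\cL^{1/5}\rceil,\qquad z=\exp(\cL^{1/4}),\qquad Y=\exp(\cL^{3/10}).
\]
Then $\log W\ll\cL^{4/5}$, so $H/W>\exp(\cL^{4/5})$. Apply Lemma \ref{lem:interpolation} to the polynomial $x\mapsto F(n_0+dx)$. By the hypothesis on $n_0$, for each integer $d\ne0$ there are fewer than $K$ integers $i\in[1,Y]$ for which $n_0+id$ is exceptional.

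For an exceptional $n$, write $n-n_0=id$, where $i\ge1$ has no prime factor greater than $z$ and $d$ has no prime factor up to $z$. The sum of $\log i$ over all positive integers $n\le N$ other than $n_0$ is
\[
\ll N\sum_{p\le z}\frac{\log p}{p-1}\ll N\log z.
\]
So $i>Y$ for only $O(N\log z/\log Y)=O(N\cL^{-1/20})$ values of $n$. By the upper bound sieve \cite{HR}, there are $O(N/\log z)$ possibilities for $d$. So the number of exceptional $n$ with $i\le Y$ is $O(KN/\log z)=O(N\cL^{-1/20})$ as well. \qed

\end{document}
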